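\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem0}{Theorem}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Lin}{\mathcal L}
\newcommand{\Kom}{\mathcal K}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\X}{\mathfrak X}
\newcommand{\Ex}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\NA}{NA}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\diam}{diam}

\begin{document}

\title{A Banach space on which every operator attains its norm}
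\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct an infinite-dimensional real Banach space $E$ on which every bounded linear operator attains its norm, answering a question of Ostrovskii. The space $\Lin(E)$ is reflexive. Hence the approximation hypothesis cannot be removed from the theorem of Holub and Mujica, nor from its extension by Dantas, Jung and Mart\'inez-Cervantes. We first build a reflexive space $\X$ such that every operator from a subspace of $\X$ into $\X$ is a multiple of the inclusion plus a compact operator. The space $E$ is a renorming of a subspace of $\X$ without the compact approximation property.
\end{abstract}

\maketitle

\section{Introduction}

By James' theorem, if every operator from $E$ into a non-zero space $F$ attains its norm, then $E$ is reflexive. On a reflexive space all compact operators attain their norms. Holub \cite{H} proved that, for reflexive $E$ and $F$ one of which has the approximation property, compactness is the only possible reason for all operators to attain their norms. He suggested that the approximation property might be superfluous. Mujica \cite{Mu} weakened it to the compact approximation property, and Dantas, Jung and Mart\'inez-Cervantes removed the reflexivity of $F$.

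\begin{theorem0}[{\cite[Theorem B]{DJM}}]
For a reflexive space $E$ and a Banach space $F$, consider the statements:
\begin{itemize}
\item[(a)] $\Kom(E,F)=\Lin(E,F)$;
\item[(b)] $\NA(E,F)=\Lin(E,F)$;
\item[(c)] $B_{\Kom(E,F)}$ is closed in the strong operator topology;
\item[(d)] $(\Lin(E,F),\tau_c)^*=(\Lin(E,F),\|\cdot\|)^*$.
\end{itemize}
Then {\rm(a)$\Rightarrow$(b)$\Rightarrow$(c)} and {\rm(a)$\Rightarrow$(d)$\Rightarrow$(c)}. All four are equivalent if the pair $(E,F)$ has the bounded compact approximation property.
\end{theorem0}

Later versions, for multilinear maps \cite{GLM} and for adjoints \cite{DJMa}, keep an approximation hypothesis. The case $E=F$ of the problem of removing it is the following question of Ostrovskii (\cite[\S12]{MP}, \cite[Problem 217]{GMZ}).

\begin{center}
\emph{Is there an infinite-dimensional Banach space\\ on which every operator attains its norm?}
\end{center}

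This question, and the weaker one of whether $\Lin(E)$ can be reflexive for an infinite-dimensional $E$, are recorded as open in \cite{DJMa}. That paper shows that on $c_0$ and $\ell_1$ the \emph{second adjoint} of every operator attains its norm. We answer both questions affirmatively.

The first step is isomorphic. Argyros and Haydon \cite{AH} constructed a non-reflexive space on which every operator is a scalar multiple of the identity plus a compact operator, and raised the question of a reflexive example.

\begin{main}\label{A}
There is a reflexive space $\X$ with a Schauder basis, of no cotype $q<4$, such that for every closed subspace $Z\subset\X$, every operator from $Z$ into $\X$ is a scalar multiple of the inclusion plus a compact operator.
\end{main}

The second step is isometric, and its proof is independent of the first.

\begin{main}\label{B}
Let $Z$ be a separable reflexive real Banach space without the compact approximation property such that $\Lin(Z)=\mathbb R\Id+\Kom(Z)$. Then $\Lin(Z)$ is reflexive, and $Z$ has an equivalent norm for which every operator on $Z$ attains its norm.
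\end{main}

A theorem of Szankowski links the two steps and gives our main result.

\begin{main}\label{C}
There is an infinite-dimensional separable real Banach space $E$ such that $\NA(E)=\Lin(E)$ and $\Lin(E)$ is reflexive. The pair $(E,E)$ satisfies {\rm(b)}, {\rm(c)} and {\rm(d)}, but not {\rm(a)}. There is also a pair of reflexive spaces that satisfies {\rm(d)} but not {\rm(b)}.
\end{main}

The construction of $\X$ uses several known devices. The coding comes from Maurey and Rosenthal \cite{MR} and Gowers and Maurey \cite{GM}. Summing the defining seminorms and constraining successive pieces go back to Odell and Schlumprecht \cite{OS}. Such constraints were developed by Argyros and Motakis, whose spaces in \cite{AM1,AM2} are the closest to ours. The point here is to take an $\ell_4$-sum, over \emph{all} dyadic scales, of operations with the Hilbertian normalization. Flat sums of an arbitrary block sequence then have a recognizable scale, so the coding applies to the sequence itself and detects non-compactness, rather than only the failure of strict singularity. The reflexivity assertion in Theorem \ref{B} is a standard duality argument (compare \cite{GS}); the new part of that theorem is the renorming.

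\section{Preliminaries}

All spaces are real. We write $\Lin(E,F)$, $\Kom(E,F)$ and $\NA(E,F)$ for the bounded, compact and norm-attaining operators, and omit $F$ when $F=E$. The topology of uniform convergence on compact sets is denoted by $\tau_c$. A space $E$ has the \emph{compact approximation property} (CAP) if $\Id$ lies in the $\tau_c$-closure of $\Kom(E)$. The $\tau_c$-continuous functionals on $\Lin(E,F)$ are those induced by $E\widehat\otimes_\pi F^*$ \cite[5.5]{DF}.

We use Szankowski's theorem \cite{Sz} in the following form.

\begin{theorem}[{\cite[Theorem 1.g.6]{LT}}]\label{sz}
If every closed subspace of a Banach space $X$ has the CAP, then $X$ has type $2-\eps$ and cotype $2+\eps$ for every $\eps>0$.
\end{theorem}

Vectors and functionals in $c_{00}$ are paired in the usual way. The smallest interval containing $\supp x$ is $\ran x$. We write $x<y$ if $\max\supp x<\min\supp y$, and $Ix$ for the restriction of $x$ to an interval $I$. A \emph{block sequence} is a sequence $x_1<x_2<\cdots$ of non-zero vectors of $c_{00}$. A vector is \emph{rational} if its coordinates are.

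\section{The Results}

\subsection{The space $\X$}

Put $\theta=1/8$, and split $\Sigma=\{4,4^2,4^3,\dots\}$ into disjoint infinite sets $\Sigma_1,\Sigma_2,\dots$. Consider all tuples $(m,f_1,\dots,f_l)$ with $m,l\ge1$ and $f_1<\dots<f_l$ non-zero and rational. Fix an injective map $\sigma$ that assigns to each such tuple an element of $\Sigma_m$ larger than $\max\supp f_l$.

\begin{definition}
Let $\cW_p$ $(p\ge0)$, $\cA_k$ $(k\ge0)$ and $\cB_m$ $(m\ge1)$ be the smallest subsets of $c_{00}$ with the following properties.
\begin{enumerate}
\item $\cW_p$ is convex and contains every $\pm e_n^*$. It also contains every finite sum
\[\theta\Big(\sum_{k\ge p}\alpha_kf_k+\sum_{m\ge p}\beta_mg_m\Big),\qquad f_k\in\cA_k,\ g_m\in\cB_m,\ \|(\alpha,\beta)\|_{4/3}\le1 .\]
\item $\cA_k$ contains $2^{-k}(f_1+\dots+f_d)$ whenever $0\le d\le4^k$, $f_1<\dots<f_d$ are non-zero, $f_1\in\cW_0$, and $f_i\in\cW_{\max\supp f_{i-1}}$ for $i\ge2$.
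\item $\cB_m$ contains $I\sum_{l\le d}b_lf_l$ whenever $I$ is an interval, $d\le m$, $\sum b_l^2\le1$, and $(f_l)$ is \emph{$m$-special}. This means that $f_1<\dots<f_d$ are non-zero and rational and $f_l\in\theta\cA_{k_l}$, where the \emph{weights} $k_l$ satisfy $k_1\in\Sigma_m$ and $k_l=\sigma(m,f_1,\dots,f_{l-1})$ for $l\ge2$.
\end{enumerate}
\end{definition}

We have $\cW_0\supset\cW_1\supset\cdots$ and $\theta\cA_k\subset\cW_k$. By induction on the construction, all these sets are symmetric and closed under restriction to intervals. Likewise, the supremum norms of the elements of $\cW_0$, $\cA_k$ and $\cB_m$ are at most $1$, $2^{-k}$ and $2^{-\min\Sigma_m}$, respectively. For $x\in c_{00}$ set
\[
\|x\|_{[p]}=\sup_{f\in\cW_p}f(x),\qquad \pi_k(x)=\theta\sup_{f\in\cA_k}f(x),\qquad \rho_m(x)=\theta\sup_{f\in\cB_m}f(x).
\]
Then
\begin{equation}\label{norm}
\|x\|_{[p]}=\max\Big\{\|x\|_\infty,\ \Big(\sum_{k\ge p}\pi_k(x)^4+\sum_{m\ge p}\rho_m(x)^4\Big)^{1/4}\Big\}.
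\end{equation}
Let $\X$ be the completion of $c_{00}$ under $\|\cdot\|=\|\cdot\|_{[0]}$. The unit vectors form a normalized bimonotone basis of $\X$.

Define the seminorm $\pi_k^p$ like $\pi_k$, but allowing in (2) only families contained in $\cW_p$. Define $\rho_m^p$ like $\rho_m$, but requiring in (3) that $b_l=0$ whenever $k_l<p$.

Let $p=\min\supp x$. In (2), all terms after the first one that meets $\supp x$ belong to $\cW_p$. In (3), all such terms have weight larger than $p$. Hence
\begin{equation}\label{first}
\pi_k(x)\le\theta2^{-k}\|x\|+\pi_k^p(x),\qquad
\rho_m(x)\le\theta\sup_{k\in\Sigma_m}\pi_k(x)+\rho_m^p(x).
\end{equation}
The first terms on the right contribute at most $3\theta\|x\|\le\|x\|/2$ to \eqref{norm}, because the sets $\Sigma_m$ are disjoint. So, for every $P$ and for $p=\min\supp x$,
\begin{equation}\label{basic}
\|x\|\le2\Big(\|x\|_{[P]}+\big\|(\pi_k^p(x))_{k<P}\big\|_4+\big\|(\rho_m^p(x))_{m<P}\big\|_4\Big).
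\end{equation}

\begin{lemma}\label{escape}
Let $(x_n)$ be a block sequence with $\inf\|x_n\|>0$. After passing to a subsequence, there are $\delta>0$, $p_n\to\infty$ and $h_n\in\cW_{p_n}$, supported in $\ran x_n$, with $h_n(x_n)\ge\delta$.
\end{lemma}

\begin{proof}
Otherwise $\lim_P\limsup_n\|x_n\|_{[P]}=0$. Then $\|x_n\|_{[q_n]}\to0$, where $q_n=\min\supp x_n$. Since $\pi_k^p\le2^k\|\cdot\|_{[p]}$ and $\rho_m^p\le m\|\cdot\|_{[p]}$, inequality \eqref{basic} gives $\|x_n\|\to0$, a contradiction.
\end{proof}

Say that a bounded block sequence $(x_n)$ is \emph{controlled} by non-negative sequences $\lambda,\lambda'\in\ell_4$ if there are pairwise disjoint finite sets of integers $J_n$, called \emph{windows}, such that
\[
\big\|\big((\pi_k(x_n)-\lambda_k)^+\big)_{k\notin J_n}\big\|_4+\big\|\big((\rho_m(x_n)-\lambda'_m)^+\big)_{m\notin J_n}\big\|_4\longrightarrow0 .
\]
In that case $\limsup_n\pi_k(x_n)\le\lambda_k$ and $\limsup_n\rho_m(x_n)\le\lambda_m'$. Moreover,
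\begin{equation}\label{offwindow}
\sup\{\pi_k(x_n):k\ge p,\ k\notin J_n\}\to0\qquad\text{as }p,n\to\infty.
\end{equation}
By weak compactness in $\ell_4$ and a gliding hump argument, every block sequence in $B_\X$ has a subsequence controlled by some $\lambda,\lambda'\in B_{\ell_4}$.

\begin{lemma}\label{flat}
Let $(x_n)$ be controlled by $\lambda,\lambda'$, with $\|x_n\|\le M$. Put
\[\chi(d)=M2^{-|d|/2}+4\sum_{j\ge0}\lambda_j2^{-|d-j|}\qquad(d\in\mathbb Z).\]
Fix $k,m,s,N$ and scalars $a_1,\dots,a_N$. The following estimates hold, with $o(1)\to0$ as $p,n_1\to\infty$, uniformly in $n_1<n_2<\cdots$ and in the interval $I$.
\begin{itemize}
\item[(i)] $\|I\sum_{i\le N}a_ix_{n_i}\|_{[p]}\le M(\sum_{i\in S}a_i^4)^{1/4}+o(1)$, where $S=\{i:I\cap\ran x_{n_i}\ne\emptyset\}$.
\item[(ii)] If $v=2^{-s}\sum_{i\le4^s}x_{n_i}$, then $\pi_k^p(v)\le\chi(k-s)+o(1)$.
\item[(iii)] For the same $v$, $\rho_m^p(v)\le\lambda_m'\min\{1,m4^{-s}\}^{1/2}+o(1)$.
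\end{itemize}
\end{lemma}

\begin{proof}
(i) Apply the triangle inequality to each seminorm in \eqref{norm}. Outside $J_{n_i}$, the contribution of $x_{n_i}$ is $o(1)$, as it is bounded by the tails of $\lambda,\lambda'$ and the error in the definition of control. The contributions inside the windows are disjointly supported and have $\ell_4$-norms at most $M|a_i|$.

(ii) Take $2^{-k}\sum_jf_j\in\cA_k$ with all $f_j\in\cW_p$, and let $S_j=\{i:\ran f_j\cap\ran x_{n_i}\neq\emptyset\}$.

There are at most $D=\min\{4^k,4^s\}$ indices $j$ with $|S_j|\ge2$, and each $i$ belongs to at most two of these sets $S_j$. By (i) and H\"older's inequality, these $f_j$ contribute to $\pi_k^p(v)$ at most
\[
\theta M2^{-k-s}D^{3/4}(2\cdot4^s)^{1/4}+o(1)\le M2^{-|k-s|/2}+o(1).
\]

Next, let $d_i$ be the number of $j$ with $S_j=\{i\}$. If $d_i>0$, let $r_i\le k$ be the least integer with $d_i\le4^{r_i}$. The sum of these $d_i$ functionals lies in $2^{r_i}\cA_{r_i}$. Since $\sum d_i\le4^k$, at most $\min\{4^s,4^{k-r+1}\}$ indices $i$ have $r_i=r$. So the remaining contribution is at most
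\[
2^{-k-s}\sum_i2^{r_i}\pi_{r_i}(x_{n_i})
\le\sum_{r\le k}2^{r-k-s}\min\{4^s,4^{k-r+1}\}\lambda_r+o(1)
\le4\sum_r\lambda_r2^{-|k-s-r|}+o(1).
\]

(iii) Take $I\sum_lb_lf_l\in\cB_m$ with $b_l=0$ whenever $k_l<p$, and put $L_i=\{l:k_l\in J_{n_i}\}$. By \eqref{offwindow}, $b_lf_l(Ix_{n_i})=o(1)$ for $l\notin L_i$. Also
\[\theta\sum_{l\in L_i}b_lf_l(Ix_{n_i})\le\Big(\sum_{l\in L_i}b_l^2\Big)^{1/2}\rho_m(x_{n_i}).\]
The sets $L_i$ are disjoint, and at most $\min\{m,4^s\}$ of them are non-empty. Now sum over $i$ and use the Cauchy--Schwarz inequality.
\end{proof}

The next lemma says that flat sums of an arbitrary sequence have a recognizable scale.

\begin{lemma}\label{exact}
Let $(x_n)\subset B_\X$ be controlled by $\lambda,\lambda'\in B_{\ell_4}$. There are successive sets $Q_s\subset\mathbb N$ $(s\in\Sigma)$, with $|Q_s|=4^s$ and $\min Q_s\ge s$, such that the vectors $u_s=2^{-s}\sum_{n\in Q_s}x_n$ satisfy the following.
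\begin{itemize}
\item[(i)] $\|u_s\|\le40$.
\item[(ii)] For each $m$, the sequence $(u_s)_{s\in\Sigma_m}$ is controlled, with windows $(s/2,2s)\cap\mathbb N$ and with first control sequence $(5\cdot2^{-k})_k$.
\end{itemize}
\end{lemma}

\begin{proof}
Here $\|\chi\|_4\le14$. Given $s$, Lemma \ref{flat}(i) provides $P$ such that $\|u_s\|_{[P]}\le2^{1-s/2}$ whenever $\min Q_s$ is large. Take $Q_s$ so far out that, for $p=\min\supp u_s$ and $k,m<P$, the errors in Lemma \ref{flat}(ii) and (iii) form vectors of $\ell_4$-norm at most $2^{-s}$. Then \eqref{basic} gives (i).

By \eqref{first},
\[
\pi_k(u_s)\le5\cdot2^{-k}+\chi(k-s)+\eps_{s,k},\qquad
\rho_r(u_s)\le\theta\sup_{k\in\Sigma_r}\pi_k(u_s)+\eps'_{s,r},
\]
where $\|\eps_s\|_4+\|\eps_s'\|_4\to0$. For $\eps_s'$ we have used that $(\lambda'_r\min\{1,r4^{-s}\}^{1/2})_r\to0$ in $\ell_4$.

The $\ell_4$-norm of $\chi(\cdot-s)$ outside $(s/2,2s)$ tends to $0$. These windows are pairwise disjoint, and $(s/2,2s)\cap\Sigma=\{s\}$. Thus (ii) holds, with second control sequence equal to $40$ at $m$ and to $2^{-\min\Sigma_r}$ at $r\ne m$.
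\end{proof}

For $L\in\mathbb N$, put $N_L=4+4^2+\dots+4^L$. Split $\{1,\dots,N_L\}$ into consecutive intervals $\Delta_1,\dots,\Delta_L$ with $|\Delta_t|=4^t$.

\begin{lemma}\label{long}
Let $(u_n)$ be controlled with first control sequence $(5\cdot2^{-k})_k$, and let $\|u_n\|\le40$. For every $L$ there is $P$ such that, if $n_1<\dots<n_{N_L}$ and $n_1$ is large enough, then every vector $x=\sum_{t\le L}\pm2^{-t}\sum_{i\in\Delta_t}u_{n_i}$ satisfies
\[
\|x\|\le1000L^{1/4}+2\sum_{r<P}\rho_r^p(x),\qquad p=\min\supp x .
\]
\end{lemma}

\begin{proof}
The coefficients of $x$ have $\ell_4$-norm at most $1$. So Lemma \ref{flat}(i) gives $P$ with $\|x\|_{[P]}\le41$ for large $n_1$. By Lemma \ref{flat}(ii), $\pi_k^p(x)\le\sum_{t\le L}\chi(k-t)+o(1)$ for $k<P$. Now $\|\chi\|_1\le360$, so Young's inequality gives $\|\sum_{t\le L}\chi(\cdot-t)\|_4\le360L^{1/4}$. Apply \eqref{basic}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
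\emph{Reflexivity.} By Lemma \ref{exact}(i), no functional is bounded below by a positive constant on a bounded block sequence. So the basis is shrinking.

Let $(x_n)$ be a block sequence with $\inf\|x_n\|>0$. Among the functionals given by Lemma \ref{escape} we can choose $4^k$ whose sum lies in $2^k\cA_k$. Hence some partial sum of $\sum x_n$ has norm at least $\theta\delta2^k$, where $k$ is arbitrary. So the basis is boundedly complete, and $\X$ is reflexive.

\smallskip
\emph{Cotype.} Lemma \ref{long} applies to the unit vector basis, with empty windows. The vectors $v_t=2^{-t}\sum_{i\in\Delta_t}e_{n_i}$ have norm at least $\theta$, and $\rho_r^p(x)\le2^{-p}\|x\|_1$ for every $x$. For large $n_1$ we therefore get $\|\sum_{t\le L}\pm v_t\|\le1000L^{1/4}+1$ for all signs. So $\X$ has no cotype $q<4$.

\smallskip
\emph{Operators.} Let $T\in\Lin(Z,\X)$. We claim that every normalized weakly null sequence $(z_n)$ in $Z$ has a subsequence along which $Tz_n-\alpha z_n\to0$ for some scalar $\alpha$.

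Passing to a subsequence, choose successive intervals $I_n$ such that $x_n=I_nz_n$ and $y_n=I_nTz_n$ satisfy
\[\|z_n-x_n\|+\|Tz_n-y_n\|\le2^{-n}.\]
By Lemma \ref{escape} we may assume that there are $f_n\in\cW_{p_n}$, supported in $I_n$, with $p_n\to\infty$ and $f_n(x_n)\ge\delta>0$. We may also assume that $\alpha=\lim f_n(y_n)/f_n(x_n)$ exists.

Suppose that $y_n-\alpha x_n\not\to0$. Apply Lemma \ref{escape} again, decreasing $\delta$ and $p_n$ if necessary. Along a subsequence we get $f_n'\in\cW_{p_n}$, supported in $I_n$, with $f_n'(y_n-\alpha x_n)\ge\delta$. The functional
\[
\frac{\delta}{1+\delta}\Big(f_n'-\frac{f_n'(x_n)}{f_n(x_n)}f_n\Big)\in\cW_{p_n}
\]
vanishes at $x_n$, and its value at $y_n$ is at least $\delta^2/(1+\delta)-o(1)$. Since $\cW_p$ is convex and contains every $\pm e_j^*$, we may perturb this functional to a rational one. After passing to a further subsequence, we thus have $\beta>0$ and rational $h_n\in\cW_{\max I_{n-1}}$, supported in $I_n$, with
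\[|h_n(x_n)|\le2^{-n},\qquad h_n(y_n)\ge\beta .\]
We may also assume that $(x_n)$ is controlled by sequences in $B_{\ell_4}$.

Take $Q_s$ and $u_s$ from Lemma \ref{exact}, and put $g_s=\theta2^{-s}\sum_{n\in Q_s}h_n\in\theta\cA_s$. Fix $L$ and let $m=N_L$. For a large $k_1\in\Sigma_m$, define $k_{l+1}=\sigma(m,g_{k_1},\dots,g_{k_l})$. Then $k_{l+1}>\max\supp g_{k_l}\ge k_l$, and $(g_{k_l})_{l\le m}$ is $m$-special. Put $b_l=2^{-t}$ for $l\in\Delta_t$, so that $\sum b_l^2=L$, and let
\[x=\sum_{l\le m}b_lu_{k_l}.\]
This is a combination of the $x_n$ with coefficients in $[0,1]$. Let $z$ and $y$ be the same combinations of the $z_n$ and of the $y_n$. Then $\|z-x\|\le1$ and $\|Tz-y\|\le1$. Testing against $\theta L^{-1/2}\sum b_lg_{k_l}\in\cW_0$ gives
\begin{equation}\label{lower}
\|y\|\ge\theta^2\beta\sqrt L .
\end{equation}

To estimate $\|x\|$, apply Lemma \ref{long} to $(u_s)_{s\in\Sigma_m}$. It gives a number $P$ independent of $k_1$. Put $p=\min\supp x$ and let $r<P$. Take $I\sum_jb_j'f_j''\in\cB_r$, where $(f_j'')$ is $r$-special with weights $k_j'$, and $b_j'=0$ whenever $k_j'<p$.

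The window of $u_{k_l}$ meets $\Sigma$ only in $k_l$. By \eqref{offwindow}, $b_j'f_j''(Iu_{k_l})\to0$ uniformly as $k_1\to\infty$, unless $k_j'=k_l$. This equality is impossible if $r\ne m$, so in that case $\rho_r^p(x)=o(1)$.

Let $r=m$, and consider the pairs $(j,l)$ with $k_j'=k_l$. At most two of them have $j=1$ or $l=1$. For any other pair, the injectivity of $\sigma$ gives $j=l$ and $f_i''=g_{k_i}$ for all $i<l$. So $f_l''=g_{k_l}$ for all of these other pairs except possibly the last. Moreover, $Iu_{k_l}\in\{0,u_{k_l}\}$ for all but two values of $l$. Hence at most five pairs are exceptional, and each contributes at most $40$. The rest contribute at most $\sum_l|g_{k_l}(u_{k_l})|\le1$. Thus $\rho_m^p(x)\le201+o(1)$.

For large $k_1$ we conclude that $\|x\|\le1500L^{1/4}$. With \eqref{lower} this gives
\[\theta^2\beta\sqrt L\le1+\|T\|(1+1500L^{1/4}),\]
which is false for large $L$. The claim follows.

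Finally, the scalar $\alpha$ does not depend on the sequence. Indeed, let $(z_n)$ and $(z_n')$ be normalized and weakly null, with $Tz_n-\alpha z_n\to0$ and $Tz_n'-\alpha'z_n'\to0$. Passing to subsequences, we may assume that $z_n$ and $z_n'$ are supported, up to errors tending to $0$, on disjoint intervals. The claim, applied to the normalization of $z_n+z_n'$, gives $\alpha''$ with $(\alpha-\alpha'')z_n+(\alpha'-\alpha'')z_n'\to0$ along a subsequence. By bimonotonicity, $\alpha=\alpha'$. So $z\mapsto Tz-\alpha z$ sends weakly null sequences to norm null sequences, and it is compact because $Z$ is reflexive.
\end{proof}

\subsection{The renorming}

Throughout this subsection $Z$ is as in Theorem \ref{B}. Let $V=Z\widehat\otimes_\pi Z^*$, so that $V^*=\Lin(Z)$ with $\langle S,x\otimes f\rangle=f(Sx)$.

\begin{lemma}\label{refl}
The space $\Lin(Z)$ is reflexive.
\end{lemma}

\begin{proof}
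A bounded sequence in $\Kom(Z)$ has a subsequence $(K_n)$ converging in the weak operator topology to some $\alpha\Id+K$, with $K$ compact. On bounded convex sets, the closures in the weak operator topology, the strong operator topology and $\tau_c$ agree. Since $Z$ fails the CAP, it follows that $\alpha=0$.

The space $\Kom(Z)$ embeds isometrically into $C(B_Z\times B_{Z^*})$, where both balls carry the weak topology. By dominated convergence, $K_n\to K$ weakly. So $\Kom(Z)$ is reflexive, and it has codimension one in $\Lin(Z)$.
\end{proof}

Hence $V$ is separable and reflexive, and there is $\zeta\in V$ with $\langle\alpha\Id+K,\zeta\rangle=\alpha$ for all $\alpha\in\mathbb R$ and $K\in\Kom(Z)$. Testing against $\Id$ and against compact operators shows that
\begin{equation}\label{limit}
x_n\xrightarrow{w}x,\quad f_n\xrightarrow{w}f,\quad f_n(x_n-x)\to t
\quad\Longrightarrow\quad x_n\otimes f_n\xrightarrow{w}x\otimes f+t\zeta .
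\end{equation}
We shall renorm $Z$ so that no such limit with $t\ne0$ is an extreme point of the unit ball of $V$.

Fix a normalized weakly null basic sequence $(v_i)$ in $Z$, with bounded biorthogonal functionals $v_i^*\in Z^*$. By passing to a subsequence and subtracting the weak limit of $(v_i^*)$, we may assume that $(v_i^*)$ is weakly null too. Put
\[R=\sup\|v_i^*\|\ge1,\qquad \eta=\frac1{10R}.\]

\begin{lemma}\label{packet}
Let $\eps>0$, $N\in\mathbb N$, and let $\Phi\subset Z$ be finite. There is a countably valued random triple $(i,w,w^*)\in\mathbb N\times Z\times Z^*$, called a \emph{packet}, such that $i$ takes finitely many values, all larger than $N$, and
\begin{gather*}
\|w-v_i\|\le\eps,\qquad\|w^*-v_i^*\|\le\eps,\qquad w^*|_\Phi=0,\\
\Ex w=0,\qquad\Ex w^*=0,\qquad\Ex(w\otimes w^*)=\zeta .
\end{gather*}
\end{lemma}

\begin{proof}
By \eqref{limit}, the triples $(v_i,v_i^*,v_i\otimes v_i^*-\zeta)$ tend weakly to $0$. By Mazur's theorem there is a finitely valued random index $i$, as large as we wish, for which
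\[\bar v=\Ex v_i,\qquad \bar v^*=\Ex v_i^*,\qquad \xi=\zeta-\Ex\big((v_i-\bar v)\otimes(v_i^*-\bar v^*)\big)\]
are as small in norm as we wish. By the definition of the projective norm, $\xi=\Ex(x\otimes x^*)$ for a countably valued random pair $(x,x^*)$ of uniformly small vectors. Take this pair, a symmetric random sign $r$, and $i$ to be independent.

Let $Q$ be a projection onto the span of $\Phi$, fixed in advance, and put
\[w=v_i-\bar v+rx,\qquad w^*=(\Id-Q)^*(v_i^*-\bar v^*+rx^*).\]
Then $\langle S,\Ex(w\otimes w^*)\rangle=\langle(\Id-Q)S,\zeta\rangle=\langle S,\zeta\rangle$ for every $S$. The other properties follow, since $\|Q^*v_i^*\|\to0$.
\end{proof}

Fix a norm $|\cdot|\le\|\cdot\|$ on $Z$ that induces the weak topology on bounded sets, and a countable dense set $Z_0\subset Z$.

We build a directed graph in stages. Each node $\nu$ carries a \emph{size} $a_\nu>0$ and a non-empty weakly compact set $A_\nu\subset Z$ with $\diam A_\nu\le\eta^3a_\nu$. Each edge $e\colon\nu\to c$ carries an \emph{anchor} $p_e\in A_\nu$ and a map $T_ex=z+\kappa x$. We call $z$ the \emph{translation} and $\kappa\neq0$ the \emph{ratio} of the map. The map of a path $e_1,\dots,e_k$ is $T_{e_1}\cdots T_{e_k}$, and the map of the empty path is the identity.

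We start with a root $o$, where $A_o=B_Z$ and $a_o=2\eta^{-3}$. At stage $n$ we perform one of the following tasks, with a tolerance $\eps_n\le2^{-n}$ specified below. The bookkeeping is arranged so that every task whose nodes get created is performed infinitely often.

\medskip\noindent
\textbf{Spike task} $(\mu,q,s)$, where $\mu$ is an existing node, $q\in Z_0$, and $s=\eta^ja_\mu$ for some $j\ge1$. We require $\eps_n\le\eta^3s/4$.

Write $A_\mu\cap(q+\frac14\eta^3sB_Z)$ as a finite union of non-empty weakly compact sets $D$ of $|\cdot|$-diameter at most $\eps_n$. For each $D$ choose a packet with $\eps=\eps_n/a_\mu$ and with the set $\Phi_n$ specified below. Its indices $i$ must exceed $n$ and all indices used before, and must satisfy $a_\mu|v_i|\le\eps_n$. For each such $i$, create a node $c$, the \emph{spike over $D$ with index $i$}, with
\[a_c=s,\qquad A_c=D+a_\mu v_i+\eps_nB_Z .\]
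Add an edge $\mu\to c$ with the identity map and an anchor in $D$.

\medskip\noindent
\textbf{Guard task} $(\nu,\mu)$, where $\nu$ and $\mu$ are existing nodes.

Choose finite subsets of $A_\nu$ and of $A_\mu$ such that the open $|\cdot|$-balls of radius $\eps_n$ around them cover $A_\nu$ and $A_\mu$, respectively. For each $p$ in the first set, each $q$ in the second, and each $\kappa_\gamma=\pm\eta a_\nu/a_\mu$, create a node $\gamma$, a \emph{guard of type $\mu$}, with
\begin{gather*}
\Lambda_\gamma x=p+\kappa_\gamma(x-q),\qquad U_\gamma=\{x:|x-q|<\eps_n\},\\
a_\gamma=\eta a_\nu,\qquad A_\gamma=\Lambda_\gamma\{x\in A_\mu:|x-q|\le\eps_n\}.
\end{gather*}
Add an edge $\nu\to\gamma$ with the identity map and anchor $p$.

\medskip\noindent
\textbf{Inheritance.} Suppose that an edge $e\colon\mu\to c$ is created at stage $n$, and that $\gamma$ is a guard of type $\mu$ from an earlier stage with
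\[\{x:|x-p_e|\le2^{-n}\}\subset U_\gamma .\]
Then we also create an edge $\gamma\to c$, with map $\Lambda_\gamma T_e$ and anchor $\Lambda_\gamma p_e$. This rule applies again to the inherited edges. The process stops, because a guard is created later than its type.

\medskip
Each stage adds finitely many nodes and edges, and every new edge goes from an old node to a new one. The map of a new edge is the identity or a composition $\Lambda_{\gamma_r}\cdots\Lambda_{\gamma_1}$, where each $\gamma_{l+1}$ is a guard of type $\gamma_l$. So the maps of all paths ending at new nodes belong to a finite list known at the start of the stage. Let $\Phi_n$ be the set of translations of the maps in this list.

For the same reason, we can choose $\eps_n$ so small that
\begin{equation}\label{tol}
|\kappa|\,|T_ex-p_e|\le2^{-n}\min\big(\{1\}\cup\{a_{\nu'}:\nu'\text{ old}\}\big)
\end{equation}
for every new edge $e\colon\nu\to c$, every ratio $\kappa$ of a path ending at $\nu$ (the empty path included), and every $x\in A_c$. If $c$ is a spike over $D$, we require \eqref{tol} for $x\in D$ as well. This completes the construction.

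Let $G_\nu$ be the union of the sets $T(A_c)$, where $T$ is the map of a finite path from $\nu$ to a node $c$. Points of $G_\nu$ are always considered together with such a path. Put $G=G_o$.

We record some estimates. Every edge $e\colon\nu\to c$ with ratio $\kappa$ satisfies
\[
|\kappa|a_c\le\eta a_\nu,\qquad\|T_ex-p_e-bv_i\|\le\eta^4a_\nu\quad(x\in A_c).
\]
Here $b=a_\nu\operatorname{sign}\kappa$ if $c$ is a spike with index $i$, and $b=0$ if $c$ is a guard. These inequalities are immediate for the edges added by the tasks, and inheritance preserves them because $|\kappa_\gamma|=a_\gamma/a_\mu$.

Let $g=T_{e_1}\cdots T_{e_k}x\in G_\nu$. Put $x_j=p_{e_{j+1}}$ for $j<k$ and $x_k=x$, and let $\kappa_j$ be the ratio of $T_{e_1}\cdots T_{e_{j-1}}$. Then
\[g-p_{e_1}=\sum_{j\le k}\kappa_j(T_{e_j}x_j-p_{e_j}).\]
The stages of $e_1,e_2,\dots$ increase strictly, and distinct spikes have distinct indices. We obtain three properties.
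\begin{itemize}
\item[(G1)] $\diam G_\nu\le3a_\nu$.
\item[(G2)] If the first edge $e$ of the path of $g\in G_\nu$ has stage $n$, then $|g-p_e|\le2^{1-n}\min\{1,a_\nu\}$.
\item[(G3)] If $g\in G_\nu$, $x\in A_\nu$ and $i\in\mathbb N$, then $|v_i^*(g-x)-b|\le2R\eta^3a_\nu$, where $b$ is as follows. If the $j$-th edge of the path of $g$ ends at the spike with index $i$, then $|b|\le\eta^{j-1}a_\nu$, and $b$ has the sign of the ratio of the path up to that spike. If there is no such edge, then $b=0$.
\end{itemize}
Along an infinite path from $o$, with successive nodes $\nu_j$ and maps $T_j$, the sets $\overline{T_j(G_{\nu_j})}$ decrease and have diameter at most $3\eta^ja_o$. We call their common point an \emph{end}.

Say that a sequence $(g_n)\subset G_\nu$ \emph{leaves at $\nu$ with limit $y$} if $g_n\to y$ weakly and, for each $k$ and all large $n$, the path of $g_n$ is empty or starts with an edge of stage larger than $k$. By (G2), such a limit $y$ lies in $A_\nu$.

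\begin{lemma}\label{graph}
\begin{itemize}
\item[(i)] Every sequence in $G$ has a subsequence that either converges in norm to an end, or has the form $(Tg_n')$. In the latter case, $T$ is the map of a fixed initial path from $o$ to a node $\nu$, and $(g_n')$ leaves at $\nu$.
\item[(ii)] Let $(g_n)$ leave at $\mu$ with limit $y$, and let $\gamma$ be a guard of type $\mu$ with $y\in U_\gamma$. Then $\Lambda_\gamma g_n\in G_\gamma$ for large $n$, and these points leave at $\gamma$ with limit $\Lambda_\gamma y$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) Pass to subsequences so as to make the first edge constant, then the second, and so on, for as long as this is possible. If the process never stops, a diagonal subsequence converges to an end. If it stops at $\nu$, every edge from $\nu$ is used only finitely often. Each stage has finitely many edges, so weak compactness gives the second alternative.

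(ii) For large $n$, the points $g_n$ with empty path lie in $A_\mu\cap U_\gamma$, which $\Lambda_\gamma$ maps into $A_\gamma$. For the other points, the anchors of the first edges tend to $y$ in $|\cdot|$ by (G2). So these edges are eventually inherited by $\gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
In view of Lemma \ref{refl}, only the renorming remains. Let $C$ be the closed absolutely convex hull of $G$. It is bounded and contains $B_Z$, so it is the unit ball of an equivalent norm. Let $C^\circ\subset Z^*$ be its polar, and let $\mathfrak B\subset V$ be the closed convex hull of $\{g\otimes f:g\in G,\ f\in C^\circ\}$.

The set $\mathfrak B$ is symmetric and weakly compact. The new norm of an operator $S$ is the maximum of $\langle S,\cdot\rangle$ on $\mathfrak B$, and this maximum is attained at an extreme point. So it suffices to prove that every extreme point $\omega$ of $\mathfrak B$ has the form $u\otimes f$ with $u\in C$ and $f\in C^\circ$.

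By Milman's theorem, $\omega$ is the weak limit of a sequence $g_n\otimes f_n$ with $g_n\in G$ and $f_n\in C^\circ$. We may assume that $g_n\to u\in C$ and $f_n\to f\in C^\circ$ weakly. If $g_n\to u$ in norm, we are done. Otherwise, by Lemma \ref{graph}(i), we may assume that $g_n=T_0g_n'$, where $T_0$ is the map of a path from $o$ to a node $\mu$ and $(g_n')$ leaves at $\mu$ with limit $y$. Let $\kappa_0$ be the ratio of $T_0$. We may also assume that $\tau=\lim f_n(g_n'-y)$ exists. By \eqref{limit},
\[\omega=u\otimes f+\kappa_0\tau\zeta,\qquad u=T_0y .\]
Suppose that $\tau\ne0$. Replacing $f_n$ by $-f_n$ and $\omega$ by $-\omega$ if necessary, assume that $\tau>0$. Put $a=a_\mu$ and $h=\tau/a$. We shall show that $\omega$ is not extreme.

\medskip\noindent
\emph{Step 1: the guards keep $f$ small.} Let $T$ be the map of a path from $o$ to a node $\nu$, with ratio $\kappa$. We claim that
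\begin{equation}\label{room}
|f(Tx)|\le1-\eta|\kappa|a_\nu h\qquad(x\in A_\nu).
\end{equation}
At any stage $k$ devoted to the guard task $(\nu,\mu)$, choose a guard $\gamma$, of either sign, with $y\in U_\gamma$ and with anchor within $|\cdot|$-distance $\eps_k$ of $x$. By Lemma \ref{graph}(ii), $T\Lambda_\gamma g_n'\in G$ for large $n$. Applying $f_n$ and letting $n\to\infty$ gives
\[|f(T\Lambda_\gamma y)+\kappa\kappa_\gamma\tau|\le1 .\]
As $k\to\infty$, $\Lambda_\gamma y\to x$ weakly. Since $\kappa_\gamma\tau=\pm\eta a_\nu h$ and both signs are available, \eqref{room} follows.

We deduce that
\begin{equation}\label{ends}
|f(g)|<1\quad\text{for every end }g .
\end{equation}
Indeed, let the infinite path of $g$ have nodes $\nu_j$, maps $T_j$ and ratios $\kappa_j$. Let $p_j\in A_{\nu_j}$ be the anchor of the next edge. By (G1) and (G2), the vectors $(g-T_jp_j)/(\kappa_ja_{\nu_j})$ are bounded and tend to $0$ in $|\cdot|$, hence weakly. So \eqref{room} gives $|f(g)|\le1-|\kappa_j|a_{\nu_j}(\eta h-o(1))$, which is less than $1$ for large $j$.

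\medskip\noindent
\emph{Step 2: a random perturbation.} Put $s=\eta a$, and choose $q\in Z_0$ with $\|y-q\|\le\eta^3s/4$. Let $k$ be a stage devoted to the spike task $(\mu,q,s)$. Choose a set $D\ni y$ from that stage, and let $(i,w,w^*)$ be its packet.

For each outcome of the packet, let $c$ be the spike with index $i$, and set
\[
y_1=y+aw\in A_c,\qquad h_1=(1-\eta^3)h,\qquad\varphi=f+h_1w^* .
\]
Define $h_2$ by
\begin{equation}\label{h2}
\varphi(y_1)+sh_2=f(y)+\tau .
\end{equation}
As $k\to\infty$, uniformly over the outcomes, $w$ and $w^*$ tend weakly to $0$ and $w^*(w)\to1$. Hence $h_2\to\eta^2h$, also uniformly.

For each outcome, use spike tasks at the node $c$ to choose spikes $c_n$ over sets containing $y_1$, with sizes $a_{c_n}\to0$ and indices $j_n\to\infty$. Then $j_n>k$ and $y_1+sv_{j_n}\in A_{c_n}$. Put $\psi_n=h_2v_{j_n}^*$.

We claim that, if $k$ is large enough, then every outcome satisfies
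\begin{equation}\label{claim}
\limsup_{n\to\infty}\ \sup_{g\in G}\ \epsilon(\varphi+\psi_n)(g)\le1\qquad(\epsilon=\pm1).
\end{equation}
Fix $\epsilon$. Call $g\in G$ \emph{critical} if its path passes through or ends at $c$, and the ratio $\kappa$ of the part from $o$ to $c$ satisfies $\epsilon\kappa>0$. We treat the two kinds of points separately.

\medskip\noindent
\emph{Step 3: non-critical points.} We show that, for large $k$, the inequality $\epsilon(\varphi+\psi_n)(g)\le1$ holds for all outcomes, all $n$, and all non-critical $g$.

If not, then along a sequence of stages $k\to\infty$ there are outcomes, functionals $\psi$ among the $\psi_n$, and non-critical points $g^k$ with $\epsilon(\varphi+\psi)(g^k)>1$. Along this sequence $\varphi+\psi\to f$ weakly. By \eqref{ends}, no subsequence of $(g^k)$ converges in norm to an end. So, by Lemma \ref{graph}(i), we may assume that $g^k=T\tilde g^k$, where $T$ has ratio $\kappa$ and $(\tilde g^k)$ leaves at a node $\nu$ with limit $x$. Then
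\[
\epsilon(\varphi+\psi)(g^k)=\epsilon f(Tx)+\epsilon\kappa(h_1w^*+\psi)(\tilde g^k-x)+o(1).
\]
For large $k$, the spike $c$ is not on the fixed path from $o$ to $\nu$. Since $g^k$ is not critical, the number $b$ given by (G3) for $\tilde g^k$ and $i$ satisfies $\epsilon\kappa b\le0$. Therefore
\[\epsilon\kappa w^*(\tilde g^k-x)\le2R\eta^3|\kappa|a_\nu+o(1).\]
By (G1), $|\psi(\tilde g^k-x)|\le3R\eta^2ha_\nu+o(1)$. Together with \eqref{room}, this yields
\[
\limsup_k\epsilon(\varphi+\psi)(g^k)\le1-|\kappa|a_\nu h(\eta-2R\eta^3-3R\eta^2)<1,
\]
a contradiction.

\medskip\noindent
\emph{Step 4: critical points.} A critical point has the form $Tg'$, where $g'\in G_c$ and $Tx=z+\kappa x$ is the map of one of the finitely many paths from $o$ to $c$, with $\epsilon\kappa>0$. Since $z\in\Phi_k$, we have $w^*(z)=0$.

The last edge of this path is either the original edge $\mu\to c$, or is inherited from it through guards $\gamma_1,\dots,\gamma_r$. In the second case, \eqref{tol} for $y\in D$ and the inheritance rule give $y\in U_{\gamma_1}$, $\Lambda_{\gamma_1}y\in U_{\gamma_2}$, and so on. So, in both cases, $Tg_n'\in G$ for large $n$; in the second case this follows by repeated use of Lemma \ref{graph}(ii). Applying $\epsilon f_n$ and passing to the limit, we get
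\[\epsilon f(z)+|\kappa|(f(y)+\tau)\le1 .\]
On the other hand,
\[\epsilon(\varphi+\psi_n)(Tg')=\epsilon f(z)+\epsilon\psi_n(z)+|\kappa|(\varphi+\psi_n)(g'),\]
and $\psi_n(z)\to0$. By \eqref{h2}, it is therefore enough to prove that
\begin{equation}\label{peak}
\limsup_n\ \sup_{g'\in G_c}(\varphi+\psi_n)(g')\le\varphi(y_1)+sh_2 .
\end{equation}

Since $c$ is not a guard, all edges from $c$ have the identity map. If the path of $g'$ starts with $c\to c_n$, then $\|g'-y_1-sv_{j_n}\|\le3a_{c_n}$ by (G1). Thus $(\varphi+\psi_n)(g')=\varphi(y_1)+sh_2+o(1)$ as $n\to\infty$, uniformly in such $g'$.

For any other $g'\in G_c$, property (G3) gives
\[
|v_i^*(g'-y_1)|\le2R\eta^3s,\qquad|v_{j_n}^*(g'-y_1)|\le(\eta+2R\eta^3)s .
\]
The first bound holds because a path starting at $c$ never returns to $c$. By (G2) applied at $\mu$, the set $G_c$ has $|\cdot|$-diameter at most $2^{2-k}$. Hence
\[
(\varphi+\psi_n)(g'-y_1)\le s\big(2R\eta^3h+(\eta+2R\eta^3)h_2\big)+\delta_k ,
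\]
where $\delta_k\to0$ as $k\to\infty$, independently of the outcome, of $n$ and of $g'$. Recall that $h_2\to\eta^2h$, and note that $2R\eta+\eta+2R\eta^3<1$. So the right-hand side is less than $sh_2$ for large $k$. Since $\psi_n(y_1)\to0$, this proves \eqref{peak}, and with it \eqref{claim}.

\medskip\noindent
\emph{Step 5: $\omega$ is not extreme.} Fix a large $k$. For each outcome, the points $T_0(y_1+sv_{j_n})$ lie in $G$. By \eqref{claim}, the new dual norms of $\varphi+\psi_n$ have upper limit at most $1$. So \eqref{limit} gives
\[
\omega':=(u+\kappa_0aw)\otimes(f+h_1w^*)+\kappa_0sh_2\,\zeta\in\mathfrak B .
\]
We have $\Ex\,w^*(w)=\langle\Id,\zeta\rangle=1$, so \eqref{h2} gives $\Ex(sh_2)=\tau-ah_1$. Therefore
\[
\Ex\,\omega'=u\otimes f+\kappa_0ah_1\zeta+\kappa_0(\tau-ah_1)\zeta=\omega .
\]
Finally, test against the rank-one operator $S=w^*(\cdot)w$. As $k\to\infty$, uniformly over the outcomes, $\langle S,\omega\rangle\to0$ and $\langle S,\omega'\rangle\to\kappa_0ah_1\neq0$. So $\omega'\ne\omega$ for large $k$. Thus $\omega$ is a countable convex combination of other points of $\mathfrak B$, and it is not extreme.

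This contradiction shows that $\tau=0$, that is, $\omega=u\otimes f$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{C}]
The space $\X$ does not have cotype $3$. By Theorem \ref{sz}, it has a closed subspace $Z$ without the CAP, and $Z$ is necessarily infinite-dimensional. By Theorem \ref{A}, $Z$ is separable and reflexive and $\Lin(Z)=\mathbb R\Id+\Kom(Z)$. Let $E$ be $Z$ with the norm given by Theorem \ref{B}. Then $\NA(E)=\Lin(E)$ and $\Lin(E)$ is reflexive.

So $(E,E)$ satisfies (b), and hence (c). It satisfies (d) because $\Lin(E)^*=E\widehat\otimes_\pi E^*$ by reflexivity. It fails (a) because the identity is not compact.

For the last assertion, let $E_1$ be $Z$ with the equivalent norm $\|x\|+|x|$. Condition (d) is an isomorphic invariant, so it holds for $(E_1,Z)$. The identity from $E_1$ into $Z$ has norm one, as the sequence $(v_i)$ shows, and it does not attain its norm.
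\end{proof}

\begin{remark}
Every complex-linear operator on the complexification of a real space has the form $S_1+iS_2$ with $S_1,S_2$ real operators. Hence the complexification $Z_{\mathbb C}$ of the space above is an infinite-dimensional complex reflexive space with $\Lin(Z_{\mathbb C})=\mathbb C\Id+\Kom(Z_{\mathbb C})$, and $\Lin(Z_{\mathbb C})$ is reflexive. The renorming in Theorem \ref{B} is proved here for real scalars only.
\end{remark}

\end{document}
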